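\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\rr}{\mathbf r}
\newcommand{\ind}{\mathbf 1}
\newcommand{\be}{\bar\eta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Local equilibrium of multi-species lattice gases on the Euler scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional exclusion processes with any number of species and product invariant measures, started from a slowly varying product measure. We prove that, while the Euler equations have a smooth strictly hyperbolic solution, the law of the configuration near any given site at any given time converges to the predicted equilibrium. There is no averaging in space or time, and no monotonicity is assumed. We need one condition on the curvature of the flux, which holds for every genuinely nonlinear system. The main step is to show that the relative entropy with respect to local equilibrium is $o(\sqrt N)$ on a ring of $N$ sites. It also implies that the non-equilibrium fluctuations follow the linearized Euler equations.
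\end{abstract}

\maketitle

\section{Introduction}

A flowing gas is far from equilibrium as a whole, yet a small sample of it looks like a gas in equilibrium, with its own density, velocity and temperature. This is the principle of \emph{local equilibrium}. It turns microscopic conservation laws into the Euler equations, and it allows one to speak of the pressure at a point. For stochastic lattice gases, the Euler equations have been derived in considerable generality. The principle itself, read as a statement about the system near one given point at one given time, is known in far fewer cases. We prove it for one-dimensional gases with an arbitrary number of conserved quantities.

\medskip
\noindent\textbf{Multi-species exclusion.}
Fix $d\ge1$. Each site $x$ of the ring $\T_N=\Z/N\Z$ is empty or holds a particle of one of $d$ species, which we record as $\eta_x\in\{0,e_1,\dots,e_d\}\subset\R^d$. Let $(\tau_x\eta)_y=\eta_{x+y}$, and let $\eta^{x,y}$ be $\eta$ with the contents of $x$ and $y$ exchanged. Given local functions $\kappa_1,\dots,\kappa_R\ge0$, the process has generator
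\[
\cL f(\eta)=\sum_{x}\sum_{r=1}^R\kappa_r(\tau_x\eta)\bigl(f(\eta^{x,x+r})-f(\eta)\bigr).
\]
We make two assumptions on the rates.
\begin{itemize}
\item[(A1)] For all large $N$, the uniform measure on configurations is invariant.
\item[(A2)] $\kappa_1(\eta)+\kappa_1(\eta^{0,1})>0$ whenever $\eta_0\ne\eta_1$.
\end{itemize}
Let $\cD=\{\rho\in(0,1)^d:\sum_i\rho^i<1\}$. By (A1), the product measure $\nu_\rho$ with mean $\rho\in\cD$ is invariant. We write $j(\rho)\in\R^d$ for the mean current through a bond under $\nu_\rho$.

\medskip
\noindent\textbf{Euler equations.}
Let $\T=\R/\Z$, and fix a smooth solution $\rho:[0,T]\times\T\to\cD$ of
\[
\partial_t\rho+\partial_u j(\rho)=0 .
\]
The Jacobian $Dj$ has real eigenvalues $c_1\le\dots\le c_d$ (see Section~\ref{sec:setup}). Let $\rr_1,\dots,\rr_d$ be corresponding eigenvectors, and define the mode-coupling coefficients $G^\alpha_{\beta\beta}$ by
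\[
\tfrac12D^2j(\rr_\beta,\rr_\beta)=\sum_\alpha G^\alpha_{\beta\beta}\,\rr_\alpha .
\]
We call mode $\alpha$ \emph{damped} if $G^\alpha_{\beta\beta}\neq0$ for some $\beta$. Nonlinear fluctuating hydrodynamics predicts that such modes are superdiffusive \cite{Spo14,PSSS}. We make two assumptions on the solution.
\begin{itemize}
\item[(A3)] At $\rho(t,u)$ the eigenvalues are distinct, for every $(t,u)$.
\item[(A4)] At $\rho(t,u)$ each mode $\alpha$ is damped or has $D^2j(\rr_\alpha,\rr_\alpha)=0$, for almost every $(t,u)$.
\end{itemize}
Both are automatic for $d=1$. Since $\rr_\alpha\cdot\nabla c_\alpha=2G^\alpha_{\alpha\alpha}$, (A4) holds for every genuinely nonlinear system. It also allows a linearly degenerate mode that is damped by another mode. We assume (A1)--(A4) throughout.

\medskip
Let $\mu_t$ be the law of the process at time $Nt$, and let $\nu_t$ be the product measure with mean $\rho(t,x/N)$ at site $x$. Write $H(t)=\Ent(\mu_t\mid\nu_t)$ for their relative entropy. Yau's method \cite{Yau}, carried out for systems of conservation laws by T\'oth and Valk\'o \cite{TV}, shows that $H(t)=o(N)$ if this holds at time zero. Hence the system is in local equilibrium near \emph{most} sites. That says nothing about a given site, and the distinction is a real one: at a shock of the asymmetric exclusion process, the local law converges to a mixture of two equilibria \cite{FF}.

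The pointwise statement is called \emph{conservation of local equilibrium} \cite{KL}. Spohn stated it as a conjecture for reversible lattice gases \cite[Part II, Conjecture 3.2]{Spo91}. On the Euler scale it was proved for the totally asymmetric exclusion process by Rost \cite{Ros}, and for attractive systems in \cite{AV,Lan,BM}. These proofs compare configurations through an order-preserving coupling. Such a coupling is not available for general rates, and to our knowledge the pointwise statement has remained open for them. Our main result establishes it.

\begin{theorem}\label{thm:main}
Suppose that $\mu_0=\nu_0$. For every fixed $m$,
\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \max_{A\subset\T_N,\ |A|\le m}\TV\bigl(\mu_t|_A,\nu_t|_A\bigr)=0 .
\]
In particular, for every local function $g$, the mean of $g(\tau_{\lfloor uN\rfloor}\eta)$ under $\mu_t$ converges to $\nu_{\rho(t,u)}(g)$, uniformly in $(t,u)$.
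\end{theorem}

It rests on the following improvement of Yau's bound.

\begin{theorem}\label{thm:entropy}
If $H(0)=o(\sqrt N)$, then $\sup_{t\le T}H(t)=o(\sqrt N)$.
\end{theorem}

The same estimate identifies the fluctuations around the Euler solution. These are expected to solve the linearized equations, with no noise \cite[p.~260]{Spo91}. This was proved for the totally asymmetric exclusion process \cite{Rez}, for Hammersley's process \cite{Sep}, and for a chain of oscillators with vanishing anharmonicity \cite{Xu}; see \cite{JM,LS} for diffusive systems. For smooth $\phi:\T\to\R^d$ put
\[
Y_t(\phi)=N^{-1/2}\sum_{x}\phi(x/N)\cdot\bigl(\eta_x(Nt)-\rho(t,x/N)\bigr).
\]

\begin{theorem}\label{thm:clt}
Suppose that $H(0)=o(\sqrt N)$. Let $t\le T$, and let $(\phi_s)_{s\le t}$ be a smooth solution of $\partial_s\phi+Dj(\rho)^{\mathsf T}\partial_u\phi=0$. Then $Y_t(\phi_t)-Y_0(\phi_0)\to0$ in probability.
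\end{theorem}

The equation for $\phi$ is symmetrizable hyperbolic, so $\phi_t$ can be any smooth function. When $\mu_0=\nu_0$, the finite-dimensional laws of $Y$ therefore converge to those of the solution of $\partial_tY+\partial_u(Dj(\rho)Y)=0$ with Gaussian white noise as initial condition.

For an example, give the $d+1$ states distinct velocities $v_0,\dots,v_d$, and let a state $a$ exchange with a state $b$ on its right at rate $(v_a-v_b)_+$ \cite{Kar}. Then (A1) and (A2) hold, and $j^a=\rho^a(v_a-\bar v)$ with $\bar v=\sum_{a=0}^dv_a\rho^a$. The eigenvalues are $z-\bar v$, where $z$ runs over the $d$ distinct roots of $\sum_{a=0}^d\rho^a/(v_a-z)=0$. Each has derivative $-2$ along its eigenvector $(\rho^a/(v_a-z))_a$. So all three theorems apply to every smooth solution with values in $\cD$. Three equally spaced velocities give the Leroux system of \cite{TV}.

\subsection{Outline and Overview}
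A translation of the initial measure by $o(\sqrt N)$ sites is invisible in total variation, so the local law is nearly constant over that distance. Relative entropy controls averages over blocks much longer than $H(t)$. Section~\ref{sec:shift} shows that these two facts give pointwise convergence once $H(t)=o(\sqrt N)$. This technique of combining a total variation bound for translates with block averages was used by Hoffman, Richey and Son \cite{HRS} for activated random walk.

In Section~\ref{sec:production} we obtain $H(t)=O(\sqrt N)$ by the method of Jara and Menezes \cite{JM}. This just fails to be enough. The obstruction is that fluctuations of wavelength $\sqrt N$ might be out of equilibrium, since diffusion alone relaxes them only on the Euler time scale.

Sections~\ref{sec:gradient} and~\ref{sec:block} remove the obstruction. Two different modes decorrelate because they travel at different speeds, as in \cite{Spo14}. For a damped mode, we find a local function $p$ such that $\cL p$ is a gradient, up to an error that is controlled by the entropy dissipation with an arbitrarily small constant. Decompositions of this form come from Varadhan's non-gradient method \cite{Var}, and quadratic test functions like our $p$ were used to prove superdiffusivity in equilibrium in \cite{LQSY,QV}. Here they force the covariances on scale $\sqrt N$ to take their equilibrium values. Section~\ref{sec:complete} deduces the three theorems.

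\section{Lattice Gas Setup}\label{sec:setup}

We put $n=\sqrt N$ and write $g_x=g\circ\tau_x$ for the translates of a local function. Constants $c,C>0$ may depend on the rates, on the solution $\rho$ and on fixed test functions, but not on $N$.

\medskip
\noindent\textbf{Currents.}
We have $\cL\eta_x=w_{x-1}-w_x$, where
\[
w=\sum_{r=1}^R\ \sum_{x\le0<x+r}\kappa_r(\tau_x\eta)(\eta_x-\eta_{x+r}),\qquad j(\rho)=\nu_\rho(w).
\]
By (A1), the adjoint $\cL^*$ with respect to $\nu_\rho$ is the generator with rates $\kappa_r(\eta^{0,r})$. Its current $w^*$ has mean $-j(\rho)$. Enlarging $R$, we assume that the rates and both currents depend only on $[-R,R]$.

Let $\chi=\chi(\rho)$ be the covariance matrix of $\eta_0$, so that $Dj\,\chi=\sum_x\nu_\rho(w\,(\eta_x-\rho)^{\mathsf T})$. Multiply the identity
\[
\nu_\rho\bigl((\cL\eta_0)(\eta_x-\rho)^{\mathsf T}\bigr)=\nu_\rho\bigl((\eta_0-\rho)(\cL^*\eta_x)^{\mathsf T}\bigr)
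\]
by $x$ and sum over $x$. This gives the Onsager relation of \cite{TV},
\begin{equation}\label{eq:onsager}
Dj\,\chi=\chi\,Dj^{\mathsf T}.
\end{equation}
Hence there is a matrix $U$ with $U\chi U^{\mathsf T}=I$ and $U\,Dj\,U^{-1}=\operatorname{diag}(c_\alpha)$. We take the $\rr_\alpha$ to be the columns of $U^{-1}$; condition (A4) does not depend on this normalization.

\medskip
\noindent\textbf{Local entropies.}
At a given time $t$, write $E_t$ for expectation under $\mu_t$, and put $\rho_y=\rho(t,y/N)$ and $\be_y=\eta_y-\rho_y$. Since $\nu_t$ is a product measure, Shearer's inequality gives
\begin{equation}\label{eq:shearer}
\sum_{A\in\mathcal A}\Ent(\mu_t|_A\mid\nu_t|_A)\le qH(t)
\end{equation}
whenever each site lies in at most $q$ sets of the family $\mathcal A$. Let $H_z^\ell$ be the relative entropy of the marginals on $[z-\ell,z+\ell]$. Then $\sum_zH_z^\ell\le(2\ell+1)H$.

If $S$ depends only on this interval and $\nu_t(e^{cS^2})\le2$, the entropy inequality gives
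\begin{equation}\label{eq:subg}
E_tS^2\le C(1+H_z^\ell),\qquad E_t\bigl[S^2\ind_{|S|>\Lambda}\bigr]\le C\bigl(H_z^\ell+e^{-c\Lambda^2/2}\bigr).
\end{equation}
By Hoeffding's inequality, this applies when $S$ is $\ell^{-1/2}$ times a sum of $O(\ell)$ bounded, $\nu_t$-centered local functions with bounded overlap.

\medskip
\noindent\textbf{Dissipation.}
Write $\eta^z=\eta^{z,z+1}$ and $\nabla_z\Psi(\eta)=\Psi(\eta^z)-\Psi(\eta)$, and define
\[
\cE_z=\sum_\eta\Bigl(\sqrt{\mu_t(\eta^z)}-\sqrt{\mu_t(\eta)}\Bigr)^2,\qquad \cE=\sum_z\cE_z .
\]
We say that $h$ is \emph{odd at $z$} if $h(\eta^z)=-h(\eta)$.

\begin{lemma}\label{lem:parts}
If $h$ is odd at $z$, then for every function $\Psi$,
\[
|E_t[\Psi h]|\le\bigl(\|\Psi\|_\infty\sqrt{\cE_z}+\|\nabla_z\Psi\|_\infty\bigr)\,(E_th^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Replacing $\Psi$ by $\Psi'=\Psi+\frac12\nabla_z\Psi$ costs at most the second term. Now $\Psi'h$ is odd at $z$, so its mean is $\frac12\sum_\eta\Psi'h\,(\mu_t(\eta)-\mu_t(\eta^z))$. Factor this difference of squares and apply Cauchy--Schwarz, noting that $h^2$ is invariant under the exchange.
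\end{proof}

\subsection{Replacement by Block Averages}
Let $g$ be a function of the sites in $[-R,R]$. In this subsection $R$ may be replaced by any larger integer, and constants depend on $g$ only through $R$ and $\|g\|_\infty$. Put $\hat g(\rho)=\nu_\rho(g)$ and
\[
\tilde g_y=g_y-\hat g(\rho_y)-D\hat g(\rho_y)\be_y .
\]
A \emph{monomial} is a product of coordinates of $\be$ at distinct sites. Since every function of one site is affine in $\eta_x$, we can expand
\begin{equation}\label{eq:expand}
\tilde g_y=\sum_{|b|\le R}\ell_b(\rho_y)\cdot(\be_{y+b}-\be_y)+\sum_Mc_M(\rho_y)M_y+O(N^{-1}).
\end{equation}
The coefficients are polynomials, and $M$ runs over the monomials of degree at least two in $[-R,R]$. For $R<k\le N/10$ define
\[
\be_y^\pm=\frac1k\sum_{i=1}^k\be_{y\pm(R+i)} .
\]
Let $g_y^k$ be the second sum in \eqref{eq:expand}, with the leftmost and rightmost factors of each monomial replaced by the same coordinates of $\be_y^-$ and $\be_y^+$. The monomials of degree two contribute a bilinear form in $(\be_y^-,\be_y^+)$ which agrees with $\frac12D^2\hat g(\rho_y)$ on the diagonal. The others keep a nonempty middle factor. By \eqref{eq:subg},
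\begin{equation}\label{eq:gk}
E_t|g_y^k|\le C(1+H_y^{4k})/k,\qquad\text{so}\qquad\sum_yE_t|g_y^k|\le C(N/k+H).
\end{equation}

The next lemma is a version of the main lemma of \cite{JM}, which builds on the second-order Boltzmann--Gibbs principle of \cite{GJ,GJS}.

\begin{lemma}\label{lem:replace}
Let $|a_y|\le1$, $|\Psi|\le1$, and $|\nabla_z\Psi|\le\gamma$ for all $z$. Then
\[
\Bigl|E_t\Bigl[\Psi\sum_ya_y(\tilde g_y-g^k_y)\Bigr]\Bigr|\le C\sum_z\bigl(\sqrt{\cE_z}+\gamma+N^{-1}\bigr)\sqrt{k(1+H_z^{4k})},
\]
where $z$ runs over the sites within distance $2k$ of the support of $a$. If $\gamma=O(N^{-1})$, the right side is at most
\begin{equation}\label{eq:global}
C\bigl(\sqrt{N\cE}+1\bigr)\sqrt{k+k^2H/N}.
\end{equation}
\end{lemma}

\begin{proof}
Write a monomial as $M_y=\be^i_{y+b}M^\circ_y\be^{i'}_{y+b'}$, where $b$ and $b'$ are its extreme sites. There are weights $\pi(s)\in[0,1]$, supported on $b'\le s<R+k$, such that
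\[
\be_{y+b'}-\be_y^+=\sum_s\pi(s)(\be_{y+s}-\be_{y+s+1}).
\]
So replacing the rightmost factor changes $\sum_ya_yc_M(\rho_y)M_y$ by
\[
\sum_z(\be^{i'}_z-\be^{i'}_{z+1})V_z,\qquad V_z=\sum_ya_yc_M(\rho_y)\pi(z-y)\,\be^i_{y+b}M^\circ_y .
\]
The function $V_z$ depends only on sites to the left of $z$, and \eqref{eq:subg} gives $E_tV_z^2\le Ck(1+H_z^{4k})$.

Replacing the leftmost factor next produces a sum of the same form. Its coefficient $V'_z$ depends only on sites to the right of $z+1$, and $|V'_z|\le C\sum_{|y-z|\le R+k}|\be_y^+|$. Hence $V_z'$ obeys the same bound as $V_z$. The first sum in \eqref{eq:expand} also has this form, with bounded deterministic coefficients.

In each case $\be_z-\be_{z+1}=\eta_z-\eta_{z+1}+O(N^{-1})$, and $(\eta_z-\eta_{z+1})V_z$ is odd at $z$. Lemma~\ref{lem:parts} gives the first claim. The second follows from Cauchy--Schwarz and \eqref{eq:shearer}.
\end{proof}

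\section{Comparing the process with its translates}\label{sec:shift}

We first show how an entropy bound passes to a prescribed set of sites.

\begin{lemma}\label{lem:shift}
Suppose that $\mu_0=\nu_0$. For all $t\le T$, $A\subset\T_N$ and $1\le\ell\le N$,
\[
\TV(\mu_t|_A,\nu_t|_A)\le\frac{C\ell}{\sqrt N}+\sqrt{\frac{|A|\,H(t)}{2\ell}} .
\]
\end{lemma}

\begin{proof}
The one-site means of $\nu_t$ and of its translate $\tau_k\nu_t$ differ by $O(k/N)$ and stay in a compact subset of $\cD$. So $\Ent(\tau_k\nu_t\mid\nu_t)\le Ck^2/N$, and Pinsker's inequality gives $\TV(\tau_k\nu_t,\nu_t)\le Ck/\sqrt N$. The dynamics commutes with translations, so
\[
\TV(\tau_k\mu_t,\mu_t)\le\TV(\tau_k\nu_0,\nu_0)\le Ck/\sqrt N .
\]
Therefore, for $0\le k<\ell$,
\[
\TV(\mu_t|_A,\nu_t|_A)\le C\ell/\sqrt N+\TV(\mu_t|_{A+k},\nu_t|_{A+k}).
\]
Each site lies in at most $|A|$ of the sets $A+k$. Average over $k$, and apply Pinsker's inequality and \eqref{eq:shearer}.
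\end{proof}

\section{Entropy production}\label{sec:production}

Define the chemical potential by $\lambda^i=\log\bigl(\rho^i/(1-\sum_{i'}\rho^{i'})\bigr)$, so that $D\lambda=\chi^{-1}$. Put $a(t,u)=-\partial_u\lambda(\rho(t,u))$ and $a_y=a(t,y/N)$.

\begin{lemma}\label{lem:production}
For $R<k\le n$ and $0<t\le T$,
\begin{equation}\label{eq:production}
H'(t)+cN\cE(t)\le Ck+CH(t)+E_t\sum_ya_y\cdot w_y^k ,
\end{equation}
with constants independent of $k$. If $H(0)\le n$, then for $s\le t\le T$,
\begin{equation}\label{eq:apriori}
H(t)+\int_0^TN\cE\le Cn,\qquad H(t)\le H(s)+Cn(t-s).
\end{equation}
\end{lemma}

\begin{proof}
Write $H=\sum_\eta\mu_t\log\mu_t-E_t\log\nu_t$, and let $r(\eta,\eta')$ be the jump rates of $\cL$. The derivative of the first term is
\[
N\sum_{\eta,\eta'}r(\eta,\eta')\mu_t(\eta)\log\frac{\mu_t(\eta')}{\mu_t(\eta)} .
\]
We use $p\log(q/p)\le q-p-(\sqrt q-\sqrt p)^2$. The terms $q-p$ sum to zero by (A1), and the remaining terms are at most $-cN\cE$ by (A2).

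For the second term, \eqref{eq:onsager} and the Euler equations give $\partial_t\lambda=-Dj^{\mathsf T}\partial_u\lambda$. Hence
\begin{align*}
(\partial_t+N\cL)\log\nu_t&=\sum_y\bigl(\partial_t\lambda\cdot\be_y+\partial_u\lambda\cdot w_y\bigr)+O(1)\\
&=-\sum_ya_y\cdot\bigl(\tilde w_y+j(\rho_y)\bigr)+O(1).
\end{align*}
By \eqref{eq:onsager}, the form $j\cdot d\lambda$ is closed on $\cD$, and therefore exact. Its integral along the loop $\rho(t,\cdot)$ vanishes, so $\sum_ya_y\cdot j(\rho_y)=O(1)$. We have shown that
\[
H'+cN\cE\le E_t\sum_ya_y\cdot\tilde w_y+C .
\]
Apply Lemma~\ref{lem:replace} with $\Psi=1$. For $k\le n$, the error \eqref{eq:global} is at most $\frac c2N\cE+C(k+H)$, which proves \eqref{eq:production}. Taking $k=\lfloor n\rfloor$ and using \eqref{eq:gk} gives $H'+cN\cE\le C(n+H)$. Gronwall's inequality now yields \eqref{eq:apriori}.
\end{proof}

\section{Approximating gradients by the generator}\label{sec:gradient}

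This section concerns a single equilibrium measure $\nu=\nu_\rho$. Put $\zeta_x=U(\eta_x-\rho)$ and $w^\alpha=(Uw)^\alpha$. The products of coordinates of $\zeta$ at distinct sites form an orthonormal basis of $L^2(\nu)$, and we call them \emph{normal monomials}. Under $\nu_{\rho+s\rr_\beta}$, the mean of $\zeta^\gamma_x$ is $s\delta_{\beta\gamma}$. Expanding $Uj(\rho+s\rr_\beta)$ in powers of $s$ therefore gives
\begin{equation}\label{eq:coeff}
\sum_x\nu(w^\gamma\zeta_x^\beta)=c_\beta\delta_{\beta\gamma},\qquad\sum_{x<y}\nu(w^\gamma\zeta^\beta_x\zeta^\beta_y)=G^\gamma_{\beta\beta}.
\end{equation}

\begin{lemma}\label{lem:gradient}
For each $J\ge1$ there is a finitely supported even function $K$ on $\Z$, with $K=1$ on $[-16R,16R]$ and $\sum_{r\ge1}K(r)=0$, for which the following holds. For every $\beta$, the function $p=\sum_{r\ge1}K(r)\zeta_0^\beta\zeta_r^\beta$ satisfies
\[
\cL p=h+g-g_1,
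\]
where $h$ and $g$ are local, $h$ is odd at $0$, and
\begin{equation}\label{eq:overlaps}
\nu(h^2)\le\frac CJ,\qquad\sum_x\nu(g\,\zeta_x^\gamma)=\sum_x\nu(p\,w_x^\gamma)=G^\gamma_{\beta\beta}\quad\text{for all }\gamma.
\end{equation}
The constant $C$ does not depend on $J$. The functions $h$ and $g$ depend continuously on $(\rho,U)$, and their ranges depend only on $J$. All bounds are uniform for $\rho$ in a compact subset of $\cD$.
\end{lemma}

\begin{proof}
We abbreviate $\zeta^\beta$ to $\zeta$. We first work at a single scale $m\ge16R$, divisible by $4$. Put $\sigma=(3m-1)/(4m)$ and
\[
D(r)=\frac{1+\sigma}m\ind_{m<r\le2m}-\frac\sigma m\ind_{3m<r\le4m},\qquad K_m(r)=\sum_{s>|r|}D(s).
\]
Then $K_m=1$ on $[-m,m]$, and $\sum_{r\ge1}K_m(r)=\sum_s(s-1)D(s)=0$. Let $p^{(m)}$ be the corresponding function $p$.

For $r\le R$, exchanging the sites $b$ and $b+r$ changes $\sum_xp^{(m)}_x$ by
\begin{equation}\label{eq:jump}
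(\zeta_b-\zeta_{b+r})\sum_z\bigl(K_m(b+r-z)-K_m(b-z)\bigr)\zeta_z .
\end{equation}
Write $f\simeq f'$ if $\sum_x(f-f')_x=0$ on all large rings. In that case the coefficients in $f-f'$ of the translates of any normal monomial sum to zero, so $f-f'=g-g_1$ for a local $g$. Telescoping the difference in \eqref{eq:jump} over the bonds between $b$ and $b+r$, we find
\begin{equation}\label{eq:Lp}
\cL p^{(m)}\simeq w^\beta\sum_{r>m}D(r)(\zeta_r-\zeta_{1-r}).
\end{equation}

We claim that $\cL p^{(m)}\simeq h^{(m)}$, where $h^{(m)}$ is odd at $0$ and its expansion in normal monomials has the following properties. Each monomial has diameter in $[m/8,5m]$, each coefficient is $O(1/m)$, and the absolute values of the coefficients sum to $O(m)$.

To construct $h^{(m)}$ we transform monomials by nearest-neighbor exchanges, which we call steps. If $M'$ arises from $M$ by a step at $z$, then $M-M'\simeq(M-M')_{-z}$, and the latter function is odd at $0$. Expand $w^\beta$ in \eqref{eq:Lp} in normal monomials. The constant term contributes nothing, since $\zeta_r\simeq\zeta_{1-r}$.

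In each term of degree one, move the factor to site $0$ in at most $R$ steps. By \eqref{eq:coeff}, what remains for each $r$ is
\[
c_\beta D(r)\,\zeta_0(\zeta_r-\zeta_{1-r})\simeq c_\beta D(r)\,\zeta_0(\zeta_r-\zeta_{r-1}),
\]
which is one more step. Every monomial met here determines $r$ up to $O(1)$ choices, so its coefficient is $O(1/m)$.

Now let $M$ be a term of degree at least two. For each integer $s\in(m/4,m/2]$, we pass from $M\zeta_r$ to a translate of $M\zeta_{1-r}$ in three stages.
\begin{enumerate}
\item Move the rightmost factor of $M$ to site $s$.
\item Move the factor $\zeta$ leftwards from $r$ to $2-r$. This pushes each of the other factors one site to the right.
\item Move the factor now at $s+1$ back, to one site right of its original position.
\end{enumerate}
This takes $O(m)$ steps, and the diameter stays in $[m/8,5m]$. Give the path the weight $4D(r)/m$, and sum over $r$ and $s$. The total absolute weight of the steps is $O(m)$.

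For given $r$ and $s$, only $O(1)$ steps produce a translate of a given monomial. A monomial met in the first or third stage determines $r$ up to $O(1)$ choices, because the leftmost factor of $M$ and the factor $\zeta$ are at rest. Its coefficient is therefore $O(\max|D|)=O(1/m)$. A monomial met in the second stage determines $s$ up to $O(1)$ choices. Its coefficient is therefore $O(m^{-1}\sum_r|D(r)|)=O(1/m)$. This proves the claim.

By orthonormality, $\nu((h^{(m)})^2)\le C$. For the scales $m=16R\cdot64^i$, $1\le i\le J$, the ranges of diameters are disjoint, so the functions $h^{(m)}$ are orthogonal. Let $K$, $p$ and $h$ be the averages over these $J$ scales. Then $\cL p=h+g-g_1$ and $\nu(h^2)\le C/J$.

It remains to compute the two sums in \eqref{eq:overlaps}. Since $K=1$ on $[-2R,2R]$, \eqref{eq:coeff} gives
\[
\sum_x\nu(p\,w_x^\gamma)=\sum_{x<y}K(y-x)\,\nu(w^\gamma\zeta_x\zeta_y)=G^\gamma_{\beta\beta}.
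\]
With $w^*$ in place of $w$ the sum is $-G^\gamma_{\beta\beta}$, because $w^*$ has mean $-j$. Finally, $h$ has no terms of degree one, so summation by parts gives
\[
-\sum_x\nu(g\,\zeta_x^\gamma)=\sum_xx\,\nu(\zeta_x^\gamma\,\cL p)=\sum_xx\,\nu(p\,\cL^*\zeta^\gamma_x)=\sum_x\nu(p\,w^{*\gamma}_x)=-G^\gamma_{\beta\beta}.\qedhere
\]
\end{proof}

\section{Block averages on the scale $\sqrt N$}\label{sec:block}

In this section we assume $H(0)\le n$ and look at the process from a random point. Choose $s\in[0,T]$ and $x\in\{0,\dots,N-1\}$ uniformly, and then sample $\eta$ from $\mu_s$. Write $\bE_N$ for the resulting expectation, and put $\theta=(s,x/N)$.

By (A3), we may choose $U=U(\theta)$ smooth on $[0,T]\times[0,1]$. The objects $\nu$, $\zeta$, $w^\alpha$, $c_\alpha$ and $G^\alpha_{\beta\beta}$ of Section~\ref{sec:gradient} are now taken at the density $\rho(\theta)$. From \eqref{eq:shearer} and \eqref{eq:apriori}, for all $z$ and all fixed $L\ge1$,
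\begin{equation}\label{eq:local}
\bE_N\,\cE_{x+z}\le Cn^{-3},\qquad\bE_NH^{Ln}_{x+z}\le CL .
\end{equation}

For piecewise continuous $\varphi$ with support in $[-L,L]$, define the vector
\[
\xi_N(\varphi)=n^{-1/2}\sum_{y\in\Z}\varphi(y/n)\,U(\theta)\be_{x+y}.
\]
By \eqref{eq:subg} and \eqref{eq:local}, $\limsup_N\bE_N|\xi_N(\varphi)|^2\le C_L\|\varphi\|_2^2$. So every subsequence has a further subsequence along which $(\theta,\xi_N)$ converges in finite-dimensional distributions to a limit $(\theta,\xi)$. Indeed, one extracts a limit for rational step functions $\varphi$ and extends it by this bound. The limit is linear in $\varphi$, and it is defined for all compactly supported $\varphi\in L^2$, with $\bE|\xi(\varphi)|^2\le C_L\|\varphi\|_2^2$. Expectations of continuous functions of at most linear growth also converge. We fix such a subsequence.

For $\varphi\in C_c^\infty(\R)$ write $\varphi'_N(y)=n\bigl(\varphi(\frac{y+1}n)-\varphi(\frac yn)\bigr)$.

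\begin{lemma}\label{lem:average}
Let $g$ be a local function that may depend on $\theta$, with uniformly bounded range and supremum.
\begin{enumerate}
\item If $\varphi$ is continuous with compact support, then
\[
\bE_N\Bigl|\frac1n\sum_y\varphi(y/n)g_{x+y}-\nu(g)\int\varphi\,\Bigr|^2\to0 .
\]
\item If $\varphi\in C_c^\infty$, $\Psi$ is bounded, and $|\nabla_z\Psi|\le Cn^{-3/2}$ for all $z$, then
\[
\bE_N\Bigl[\Psi\Bigl(n^{-1/2}\sum_y\varphi'_N(y)g_{x+y}-\sum_\gamma\xi_N^\gamma(\varphi')\sum_z\nu(g\,\zeta_z^\gamma)\Bigr)\Bigr]\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the relevant window, $\rho_{x+y}=\rho(\theta)+O(1/n)$. Part (1) then follows from \eqref{eq:subg} and \eqref{eq:local}.

For part (2), apply Lemma~\ref{lem:replace} and \eqref{eq:gk} with $k=\lfloor n\rfloor$ for each $\theta$, and average using \eqref{eq:local}. This gives $\bE_N[\Psi\sum_y\varphi_N'(y)\tilde g_{x+y}]=O(1)$. It remains to treat $g_{x+y}-\tilde g_{x+y}$. Since $\sum_y\varphi'_N(y)=0$, the term $\hat g(\rho_{x+y})$ contributes $O(n^{-1/2})$. The linear term contributes $D\hat g(\rho(\theta))U^{-1}\xi_N(\varphi')+O(n^{-1/2})$, and $D\hat g\,\rr_\gamma=\sum_z\nu(g\,\zeta_z^\gamma)$.
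\end{proof}

We now show that the limit has the covariance of white noise, as long as one of the two test functions has integral zero.

\begin{prop}\label{prop:white}
Let $\varphi,f\in L^2(\R)$ have compact support, with $\int f=0$. Then
\[
\bE\bigl[\xi^\alpha(\varphi)\,\xi^\gamma(f)\mid\theta\bigr]=\delta_{\alpha\gamma}\langle\varphi,f\rangle
\]
almost surely if $\alpha\ne\gamma$. If $\alpha=\gamma$, the same holds almost surely on the event that mode $\alpha$ is damped at $\rho(\theta)$.
\end{prop}

\begin{proof}
By density, we may assume that $\varphi\in C_c^\infty$ and that $f=\psi'$ with $\psi\in C_c^\infty$. Let $b=b(\theta)$ be smooth with compact support in $(0,T)\times(0,1)$. For any $\Phi(s,x,\eta)$ that is smooth in $s$, the forward equation gives
\begin{equation}\label{eq:stationary}
\bE_N\bigl[(\partial_s+N\cL)(b\Phi)\bigr]=0 .
\end{equation}

Take a smooth bounded function on $\R$ with bounded derivatives, and write $F$ and $F'$ for its value and its derivative at $\xi_N^\alpha(\varphi)$, or at $\xi^\alpha(\varphi)$ in the limit. Only $O(n)$ of the possible exchanges affect $\xi_N(\varphi)$, and each changes it by $O(n^{-3/2})$. Therefore
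\begin{equation}\label{eq:LF}
n^{3/2}\cL F=F'\sum_y\varphi_N'(y)w^\alpha_{x+y}+O(n^{-1/2}),\qquad\partial_sF=O(n^{1/2}).
\end{equation}

\smallskip
\emph{Step 1: different modes.} Let $\alpha\neq\gamma$, and let $\tilde F$ be a second such function, evaluated at $\xi_N^\gamma(\psi)$. Take $\Phi=F\tilde F$ in \eqref{eq:stationary} and divide by $n$. The expansion \eqref{eq:LF}, applied to the product, together with Lemma~\ref{lem:average}(2) and \eqref{eq:coeff}, gives
\[
\bE\bigl[b\,\bigl(c_\alpha F'\tilde F\,\xi^\alpha(\varphi')+c_\gamma F\tilde F'\xi^\gamma(\psi')\bigr)\bigr]=0 .
\]
Since $x$ is uniform, the mean of $b\Phi$ is also unchanged when $x$ is replaced by $x+1$. This replacement changes $\xi_N(\varphi)$ by $-n^{-1}\xi_N(\varphi')+O(n^{-3/2})$. Multiplying the difference by $n$ and passing to the limit, we get
\[
\bE\bigl[b\,\bigl(F'\tilde F\,\xi^\alpha(\varphi')+F\tilde F'\xi^\gamma(\psi')\bigr)\bigr]=0 .
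\]
Use the second identity with $bc_\alpha$ in place of $b$, and subtract it from the first. The function $c_\gamma-c_\alpha$ is smooth and nowhere zero, so it can be absorbed into $b$. Letting $\tilde F'$ tend boundedly to $1$, we obtain
\begin{equation}\label{eq:cross}
\bE\bigl[b\,F\,\xi^\gamma(\psi')\bigr]=0\qquad(\gamma\ne\alpha).
\end{equation}
Now let $F$ tend to the identity, with $F(0)=0$ and $|F'|\le1$. Dominated convergence gives the first assertion.

\smallskip
\emph{Step 2: equal modes.} Fix $\beta$ and $J$. Take $p$, $h$ and $g$ from Lemma~\ref{lem:gradient} at the density $\rho(\theta)$, and put
\[
X=\frac1n\sum_y\psi(y/n)\,p_{x+y}.
\]
Both $X$ and $\partial_sX$ are bounded, and $\bE_N|X|\to0$ by Lemma~\ref{lem:average}(1). Take $\Phi=FX$ in \eqref{eq:stationary} and divide by $n^{1/2}$. The time derivative is negligible by \eqref{eq:LF}, so
\begin{equation}\label{eq:three}
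n^{3/2}\,\bE_N\bigl[b\,\bigl(F\,\cL X+X\,\cL F+\Gamma\bigr)\bigr]\to0,
\end{equation}
where $\Gamma=\cL(FX)-F\cL X-X\cL F$. We evaluate the three terms in turn.

For the first term, Lemma~\ref{lem:gradient} gives
\[
n^{3/2}\cL X=n^{1/2}\sum_y\psi(y/n)h_{x+y}+n^{-1/2}\sum_y\psi'_N(y)g_{x+y+1}.
\]
By Lemma~\ref{lem:parts}, \eqref{eq:local} and Cauchy--Schwarz, the sum involving $h$ contributes at most
\[
C\Bigl(\bE_N\,\frac1n\sum_y|\psi(y/n)|\,h^2_{x+y}\Bigr)^{1/2}\le CJ^{-1/2}+o(1),
\]
with $C$ independent of $J$. The last inequality uses Lemma~\ref{lem:average}(1). By Lemma~\ref{lem:average}(2) and \eqref{eq:overlaps}, the contribution of the sum involving $g$ converges to $\sum_\gamma\bE[b\,G^\gamma_{\beta\beta}F\,\xi^\gamma(\psi')]$.

By \eqref{eq:LF}, the second term equals
\[
\frac1n\sum_{y,y'}\psi(y/n)\varphi_N'(y')\,\bE_N\bigl[b\,F'\,p_{x+y}\,w^\alpha_{x+y'}\bigr]+o(1).
\]
Let $\ell$ exceed the range of $p$ by $R+2$, and split the sum according to whether $|y-y'|>\ell$. Because $\sum_{r\ge1}K(r)=0$, the function $p$ is a finite linear combination of the functions $\zeta^\beta_0(\zeta^\beta_r-\zeta^\beta_{r+1})$ with $r\ge1$, each of which is odd at $r$. For fixed $y$, apply Lemma~\ref{lem:parts} to these functions, with
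\[
\Psi=b\,F'\sum_{|y'-y|>\ell}\varphi'_N(y')w^\alpha_{x+y'}.
\]
The sum in $\Psi$ is $O(n)$ and is unaffected by the exchanges in question. So $\|\Psi\|_\infty=O(n)$ and $\|\nabla_z\Psi\|_\infty=O(n^{-1/2})$ at those bonds. By \eqref{eq:local}, the distant pairs contribute $O(n^{-1/2})$ in total. To the remaining pairs we apply Lemma~\ref{lem:average}(1), with the local function $p\sum_{|z|\le\ell}w^\alpha_z$. By \eqref{eq:overlaps}, their contribution converges to $\langle\varphi',\psi\rangle\,\bE[b\,G^\alpha_{\beta\beta}F']$.

For the third term, $\Gamma$ is the sum over exchanges of the rate times the product of the changes in $F$ and $X$. Let $\Delta^r$ be the change in $\sum_zp_z$ when the sites $0$ and $r$ are exchanged. A Taylor expansion gives
\[
n^{3/2}\Gamma=F'\,\frac1n\sum_y(\varphi'\psi)(y/n)\,e_{x+y}+O(1/n),\qquad e=\sum_{r=1}^Rr\,\kappa_r\,(\zeta^\alpha_0-\zeta^\alpha_r)\,\Delta^r .
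\]
By \eqref{eq:jump} and the flatness of $K$ near $0$, every term of $e$ contains exactly one centered factor $\zeta_z^\beta$ with $|z|>R$. Thus $\nu(e)=0$, and the third term tends to zero by Lemma~\ref{lem:average}(1).

Insert these limits in \eqref{eq:three} and let $J\to\infty$. The terms with $\gamma\ne\alpha$ vanish by \eqref{eq:cross}, and $\langle\varphi',\psi\rangle=-\langle\varphi,\psi'\rangle$. We are left with
\[
\bE\bigl[b\,G^\alpha_{\beta\beta}\bigl(F\,\xi^\alpha(\psi')-\langle\varphi,\psi'\rangle F'\bigr)\bigr]=0 .
\]
Let $F$ tend to the identity as before. Since $b$ and $\beta$ are arbitrary, the second assertion follows.
\end{proof}

\section{Completing the Proof}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
We prove in addition that
\begin{equation}\label{eq:diss}
\int_0^TN\cE=o(n).
\end{equation}
It is enough to work along a subsequence as in Section~\ref{sec:block}. Put $\mathfrak h(t)=\limsup H(t)/n$, which is bounded by \eqref{eq:apriori}. Fix $t\le T$ and $\delta\in(0,1)$, and take $k=\lfloor\delta n\rfloor$ in \eqref{eq:production}. The constants below do not depend on $\delta$, or on the parameters $\Lambda$ and $L$ introduced later.

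Put $Z_y^\pm=\sqrt n\,\be_y^\pm$. Then $n\,a_y\cdot w_y^k$ is the sum of a bilinear form $q_y(Z^-_y,Z^+_y)$ and of finitely many terms that contain, besides a coordinate of each of $Z_y^-$ and $Z_y^+$, a nonempty monomial. All coefficients are smooth functions of the space-time point, and $q(v,v)=\frac12a\cdot D^2j(v,v)$.

Truncate the coordinates of $Z_y^\pm$ to $[-\Lambda,\Lambda]$. By \eqref{eq:subg} and \eqref{eq:shearer}, this changes $E_s\sum_ya_y\cdot w_y^k$ by at most
\[
\frac Cn\sum_{y,\pm}E_s\bigl[|Z_y^\pm|^2\ind_{|Z_y^\pm|>\Lambda}\bigr]\le CH(s)+Cn\delta^{-1}e^{-c\delta\Lambda^2}.
\]
Integrate the truncated sum over $s\in[0,t]$ and divide by $n$. Since $N=n^2$, the result is $T$ times the $\bE_N$-expectation of $\ind_{s\le t}$ times the truncated version of $n\,a_x\cdot w^k_x$.

The terms containing a monomial tend to zero. To see this, average such a term over the translates $x+y$ with $0\le y<n^{1/4}$, which does not change its expectation. Over this range $Z^\pm$ and the coefficient vary by $o(1)$, while the average of the monomial tends to zero in mean square by \eqref{eq:subg} and \eqref{eq:local}.

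For the bilinear term, put $\iota^-=\delta^{-1}\ind_{[-\delta,0]}$ and $\iota^+=\delta^{-1}\ind_{[0,\delta]}$. Then $Z_x^\pm=U^{-1}\xi_N(\iota^\pm)+o(1)$. Letting $N\to\infty$ and then $\Lambda\to\infty$, we obtain
\begin{multline}\label{eq:gronwall}
\limsup\frac1n\Bigl(H(t)+c\int_0^tN\cE\Bigr)\\
\le C\delta+C\int_0^t\mathfrak h+T\sum_{\alpha,\gamma}\bE\bigl[\ind_{s\le t}\,q_\theta(\rr_\alpha,\rr_\gamma)\,\xi^\alpha(\iota^-)\xi^\gamma(\iota^+)\bigr].
\end{multline}

By (A4), almost surely $q_\theta(\rr_\alpha,\rr_\alpha)=0$ unless mode $\alpha$ is damped. So Proposition~\ref{prop:white} applies to every term of the last sum. Let $\iota=(2L)^{-1}\ind_{[-L,L]}$ with $L\ge1$. Applying the proposition first with $f=\iota^+-\iota$ and then with $f=\iota^--\iota$, we may replace $\xi^\alpha(\iota^-)\xi^\gamma(\iota^+)$ by
\[
\xi^\alpha(\iota)\xi^\gamma(\iota)-\frac{\delta_{\alpha\gamma}}{2L}.
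\]
By Fatou's lemma, \eqref{eq:subg} and \eqref{eq:shearer},
\[
\bE\bigl[\ind_{s\le t}|\xi(\iota)|^2\bigr]\le\limsup\frac CL\,\bE_N\bigl[\ind_{s\le t}(1+H_x^{Ln})\bigr]\le\frac CL+C\int_0^t\mathfrak h .
\]

Let $L\to\infty$ and $\delta\to0$. The left side of \eqref{eq:gronwall} is then at most $C\int_0^t\mathfrak h$. Gronwall's inequality gives $\mathfrak h\equiv0$, and \eqref{eq:diss} follows. The second bound in \eqref{eq:apriori}, applied on a fine grid of times, makes the convergence of $H(t)/n$ uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eps\in(0,1)$ and take $\ell=\lceil\eps\sqrt N\rceil$ in Lemma~\ref{lem:shift}. By Theorem~\ref{thm:entropy}, the resulting bound is $C\eps+o(1)$, uniformly in $t\le T$ and $|A|\le m$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Write $X_s=Y_s(\phi_s)$, regarded as a function of $s$ and the configuration. The equations for $\phi$ and $\rho$ give
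\[
(\partial_s+N\cL)X_s=\frac1n\sum_y\partial_u\phi_s(y/N)\cdot\tilde w_y+O(1/n).
\]
An exchange changes $X_s$ by $O(N^{-3/2})$. Hence, for fixed $\omega\in\R$,
\[
\frac d{ds}E_se^{i\omega X_s}=\frac{i\omega}nE_s\Bigl[e^{i\omega X_s}\sum_y\partial_u\phi_s(y/N)\cdot\tilde w_y\Bigr]+O(1/n).
\]
Apply Lemma~\ref{lem:replace} and \eqref{eq:gk} with $\Psi=e^{i\omega X_s}$ and $k=\lfloor Ln\rfloor$. We find
\[
\bigl|E_te^{i\omega X_t}-E_0e^{i\omega X_0}\bigr|\le\frac Cn\int_0^t\Bigl((\sqrt{N\cE}+1)\sqrt{Ln+L^2H}+\frac nL+H+1\Bigr)ds .
\]
By Theorem~\ref{thm:entropy} and \eqref{eq:diss}, the right side is at most $C/L+o(1)$. Since $L$ is arbitrary, the left side tends to zero.

This holds for every sequence of initial laws with $H(0)=o(n)$. Reweighting $\mu_0$ by a function $f_N$ with $1\le f_N\le3$ gives a law with relative entropy at most $3H(0)+C$, to which the conclusion therefore applies. So, along the trajectory of the original process,
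\[
\mathbb E\bigl[f_N(\eta(0))\bigl(e^{i\omega X_t}-e^{i\omega X_0}\bigr)\bigr]\to0 .
\]
Take $f_N$ equal to $2$, to $2+\cos\omega X_0$ and to $2+\sin\omega X_0$. A linear combination of the three statements gives $\mathbb Ee^{i\omega(X_t-X_0)}\to1$. As $\omega$ is arbitrary, $X_t-X_0\to0$ in probability.
\end{proof}

\begin{remark}
Lemma~\ref{lem:shift} converts any entropy bound into the rate
\[
\TV(\mu_t|_A,\nu_t|_A)\le C\bigl(|A|(H(t)+1)/\sqrt N\bigr)^{1/3}.
\]
Our proof of Theorem~\ref{thm:entropy} passes through a subsequential limit, however, and provides no explicit bound on $H(t)/\sqrt N$.
\end{remark}

\section{Future Directions}

We have not treated systems in which a mode that is not damped appears quadratically in the current of another mode. This is the case excluded by (A4). The bound $H(t)=O(\sqrt N)$ of Lemma~\ref{lem:production} still holds there. We expect that it can be attained when the mode is diffusive, and then Theorem~\ref{thm:main} would need a different proof. For genuinely nonlinear systems, KPZ scaling predicts that $H(t)$ has order $N^{1/3}$, which would give a polynomial rate in Theorem~\ref{thm:main}.

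Two other restrictions are built into the method. After shocks form, the product measure $\nu_t$ is no longer a usable reference measure, although local equilibrium should persist away from the shocks. In higher spatial dimension, translating a non-constant profile by even one site is visible in total variation. Section~\ref{sec:shift} would then have to be replaced by a local comparison.

\end{document}
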